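\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}

\title{Near-optimal linear decision trees for RSK and linear optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Robinson--Schensted--Knuth correspondence on $k\times k$ matrices is a piecewise linear map whose standard algorithms use order $k^3$ comparisons and additions. We show that $O(k^2\log^3k)$ linear sign tests, in expectation and with zero error, suffice to find a linear piece containing the input. We also show that $O(k^2\log k)$ additions then suffice to evaluate it. The bound on tests is optimal up to logarithms, and it comes from a general theorem: a linear function can be maximized over any set of $0/1$ vectors of dimension $d$ with $O(d\log^3d)$ tests. The previous general bound was quadratic in $d$, and $d$ tests are always necessary.
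\end{abstract}

\section{Introduction}

Let $w=\{w_c:c\in[n]\times[m]\}$ be an array of real numbers. For $i\in[n]$ and $0\le j\le\min(i,m)$, define
$$
G(i,j)=\max_\pi\sum_{c\in\pi}w_c ,
$$
where $\pi$ ranges over families of $j$ disjoint up-right lattice paths from $(1,1),\dots,(j,1)$ to $(i-j+1,m),\dots,(i,m)$. For $j\ge1$ set
$$
\lambda^{(i)}_j=G(i,j)-G(i,j-1).
$$
When $w$ has nonnegative integer entries, Greene's theorem says that these numbers form the Gelfand--Tsetlin pattern of one of the two tableaux produced by the Robinson--Schensted--Knuth correspondence (RSK), see \cite{Greene,NY}. The other pattern comes from the transposed array. We use these formulas to define RSK for all real arrays.

For $m=n=k$, both the input and the output have order $k^2$ entries. Row insertion and the local piecewise linear rules use order $k^3$ comparisons and additions, and Pak and Vallejo \cite{PV} showed that many other tableau bijections are equivalent to RSK in cost. It is natural to ask whether the cubic cost is inherent. We show that it is not in the model of linear decision trees.

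A \textbf{linear test} returns the sign of $\ip wz$, in $\{-,0,+\}$, for a vector $z$ of our choice. A \textbf{randomized linear decision tree} chooses each test using the earlier answers and random bits. It has no other access to $w$, and only tests are charged. It has \textbf{zero error} if its output is always correct.

\begin{theorem}\label{T:rsk}
There is a zero-error randomized linear decision tree with the following property. On every real $n\times m$ array $w$ it makes $O(mn\log^3(2mn))$ tests in expectation. It then outputs a sequence of $O(mn\log(2mn))$ additions and subtractions which, applied to $w$, computes both Gelfand--Tsetlin patterns.

Conversely, any zero-error tree that outputs linear formulas for these patterns makes at least $(m-1)(n-1)$ tests on every input.
\end{theorem}

This is not a subcubic algorithm in the usual sense, since we do not charge for choosing a test or for forming $\ip wz$. The existence of such an algorithm is not settled here.

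\subsection{Linear optimization}

Each $G(i,j)$ is the maximum of a linear function over a fixed set of $0/1$ vectors. The bound on tests in Theorem \ref{T:rsk} turns out to need nothing more than this.

\begin{theorem}\label{T:opt}
Let $X$ be a set of integer vectors with entries in $[-W,W]$, whose affine hull has dimension $d\ge1$. Put $\ell=\log_2(4dW)$. There is a zero-error randomized linear decision tree that, for every real $w$, finds the set of maximizers of $\ip w\cdot$ on $X$ with
$$
O\big(d\ell\log^2(d\ell)\big)
$$
tests in expectation. Any zero-error tree that finds even one maximizer makes at least $d$ tests on every input.
\end{theorem}

Thus, for every $0/1$ optimization problem, the number of tests needed equals the dimension up to a polylogarithmic factor. Many problems with the same weights can also be solved together at almost no extra cost.

\begin{corollary}\label{C:many}
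Let $X_1,\dots,X_t\subset\{0,1\}^d$ be nonempty. A zero-error tree can find a maximizer of $\ip w\cdot$ in every $X_p$ with $O(d\log^3(2dt))$ expected tests in total.
\end{corollary}

For example, an optimal travelling salesman tour on $n$ cities can be found with $O(n^2\log^3n)$ tests. In a graph with $E$ real edge weights, $O(E\log^3E)$ tests find a maximum cut, a minimum Steiner tree, or shortest paths between all pairs of vertices.

To explain the proof, define the \textbf{slack} of a point $x$ by
$$
s_w(x)=\max_{x'\in X}\ip w{x'}-\ip wx .
$$
The strategy has two steps.
\begin{enumerate}
\item Show that, up to a small \emph{relative} error at every point, there are only $2^{O(d\ell)}$ slack functions that need to be considered.
\item Find a short round of tests which either discards half of these functions or removes all points of large slack.
\end{enumerate}

\begin{example}
Let $X=\{0,1\}^d$. Sorting all the values $\ip wx$ takes order $d^2$ tests, since there are $2^{\Theta(d^2)}$ threshold functions. Slacks carry far less information. The number $s_w(x)$ is the sum of $|w_i|$ over the coordinates where $x$ is wrong. So the signs of the $w_i$, together with each $|w_i|$ up to a factor $1+\eta$, determine all slacks up to that factor. If $1\le|w_i|\le2^R$ for all $i$, this leaves only $O(R/\eta)^d$ cases. Proposition \ref{P:net} proves a similar count for every lattice polytope.
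\end{example}

\subsection{The linear pieces of RSK}

A linear piece of RSK on $k\times k$ arrays is a matrix with order $k^4$ entries. The second ingredient of Theorem \ref{T:rsk} is that this matrix always has a very small circuit.

Call $w$ \textbf{generic} if its entries are linearly independent over $\mathbb Q$. In that case, the optimal families for $G(i,j-1)$ and $G(i,j)$ are unique and differ along one augmenting path. So $\lambda^{(i)}_j$ is a signed sum of entries along that path.

\begin{theorem}\label{T:add}
For every generic $w$, all these signed sums can be computed together, as linear forms, with $O(mn\log(2mn))$ additions and subtractions.
\end{theorem}

The reason is a hidden order. The augmenting paths cross each other in the plane. However, they become pairwise noncrossing once left and right are exchanged at half of the vertices, and this forces them to share most of their subpaths.

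\subsection{Related work}

Linear decision trees of polynomial depth for problems such as knapsack and the travelling salesman problem go back to Meyer auf der Heide \cite{MadH} and Kol\'inek \cite{Kolinek}. The best general bounds that we know come from point location in hyperplane arrangements. For $X\subset\{0,1\}^d$, the results of Kane, Lovett and Moran \cite{KLM} give $d\log|X|$ tests up to logarithmic factors. Hopkins, Kane, Lovett and Mahajan \cite{HKLM} reach this order, with bounded error, for arbitrary hyperplanes. Up to logarithms, this is $d^2$ in general, $n^3$ for the travelling salesman problem, and $k^4$ for RSK. Cohen-Addad et al.\ \cite{CA} obtain a bound of order $d^2$, up to logarithms, using only comparisons between feasible points. Theorem \ref{T:opt} removes the factor $\log|X|$, at the price of using randomness and general linear tests.

Several familiar ideas enter the proof of Theorem \ref{T:opt}. Bounding a triangulation by volume is B\'ar\'any's argument for counting facets of $0/1$ polytopes, see \cite{Ziegler}. The sets $M_q$ below are Macbeath regions \cite{Macbeath}, and their use is close in spirit to the work of Vernicos and Walsh \cite{VW} on Hilbert geometry. Replacing $w$ by a bounded vector is the existential part of the method of Frank and Tardos \cite{FT}. Counting scales by subset sums is due to Goemans, see \cite{Radzik}. Our final certificate is a variant of the pigeonhole argument in \cite{KLM}, and discarding hypotheses in halves is standard in learning theory \cite{Littlestone}.

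For Theorem \ref{T:add}, the flow interpretation of Greene's invariants is due to Frank \cite{Frank}. Exchanging left and right at vertices of one colour gives the conjugate surface of Goncharov and Kenyon \cite{GK}. Lemma \ref{L:cross} is a discrete relative of Rad\'o's classical argument excluding critical points of planar harmonic functions. We parse paths with the random search trees of Seidel and Aragon \cite{SA}. For the link between subword counts and compression, see \cite{KNP}.

\subsection{Organization of the paper}

Section \ref{S:slack} counts slack functions, and Section \ref{S:tree} uses this count to prove Theorem \ref{T:opt}. Section \ref{S:paths} proves Theorem \ref{T:add} and is independent of the two sections before it. Section \ref{S:cons} deduces Corollary \ref{C:many} and Theorem \ref{T:rsk}. Section \ref{S:end} lists some questions.

\section{Counting slack functions}\label{S:slack}

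\subsection{Notation and two lemmas}

We may assume that $X\subset\Z^d$ affinely spans $\R^d$. Indeed, some projection onto $d$ coordinates is injective on the affine hull of $X$. Up to an additive constant, the objective in these coordinates has coefficients that are linear in $w$. So a linear test on the new objective is a linear test on $w$.

For nonempty $Y\subset X$, define the seminorm
$$
\|u\|_Y=\max_{y,y'\in Y}\ip u{y-y'} .
$$
If $Y$ contains a maximizer of $w$, then $\|w\|_Y=\max_{y\in Y}s_w(y)$.

A list of vectors is \textbf{dissociated} if all its subset sums are distinct. Let $L$ be the largest length of a dissociated list in $\Z^d\cap[-2W,2W]^d$.

\begin{lemma}\label{L:diss}
We have $L=O(d\ell)$.
\end{lemma}

\begin{proof}
The subset sums are integer points of $[-2WL,2WL]^d$, so $2^L\le(4WL+1)^d$. Hence $L/d\le\log_2(5dW)+\log_2(L/d)$, which gives $L/d=O(\ell)$.
\end{proof}

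\begin{lemma}\label{L:probe}
For every nonempty $Y\subset X$ there is a random vector $g\in\Z^d\cap[-2dW,2dW]^d$ such that, for all $u\in\R^d$,
$$
|\ip ug|\le d\|u\|_Y\quad\text{always},\qquad
\mathbb P\big(|\ip ug|\ge\|u\|_Y/d\big)\ge\tfrac12 .
$$
\end{lemma}

We call such a $g$ a \textbf{probe} for $Y$.

\begin{proof}
If $|Y|=1$, take $g=0$. Otherwise choose a basis $b_1,\dots,b_p\in Y-Y$ of the span of $Y-Y$ with the largest absolute determinant. By Cramer's rule, every element of $Y-Y$ has coordinates in $[-1,1]$ in this basis. Therefore $|\ip u{b_i}|\ge\|u\|_Y/d$ for some $i$.

Let $g=\sum_i\epsilon_ib_i$ with independent uniform signs. The upper bound is clear. Given the other signs, one of the two choices of $\epsilon_i$ makes $|\ip ug|\ge|\ip u{b_i}|$.
\end{proof}

\subsection{A small set of candidates}

The next proposition is the heart of the proof. The size of its set depends only doubly logarithmically on the size of $w$, and one approximation to $w$ works at all scales at once.

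\begin{prop}\label{P:net}
Let $A\ge2$ and $0<\eta<1$. There is a set $\cN\subset\R^d$ with
$$
\log|\cN|=O\big(d\ell+d\log(1/\eta)+d\log\log(4A)\big)
$$
and the following property. For every $w$ with $\|w\|_\infty\le A$, there is $u^*\in\cN$ such that
$$
\|u^*-w\|_Y\le\eta\|w\|_Y
$$
for every $Y\subset X$ that contains a maximizer of $w$ and satisfies $\|w\|_Y\ge1$.
\end{prop}

\begin{proof}
Let $P$ be the convex hull of $X$, and fix a triangulation of $P$ with vertices in $X$. Every lattice simplex has volume at least $1/d!$, so there are at most $d!(2W)^d$ simplices of dimension $d$. Let $J$ be the least integer with $2^J\ge2d(d+1)WA$. Let $\mathcal Q$ be the set of points
$$
q=\frac{\sum_{i=0}^d\nu_ix_i}{\sum_{i=0}^d\nu_i},
$$
where $x_0,\dots,x_d$ span one of these simplices and each $\nu_i\in\{1,2^{-1},\dots,2^{-J}\}$. Then $|\mathcal Q|\le d!(2W)^d(J+1)^{d+1}$.

Each $q\in\mathcal Q$ is interior to $P$. So $M_q=\{z:q+z,\ q-z\in P\}$ is a symmetric convex body, and $|u|_q=\max_{z\in M_q}\ip uz$ is a norm. By the usual packing argument, the ball $\{|u|_q\le3\}$ has an $\eta/(3(d+1))$-net $\cN_q$ in this norm with at most $(1+18(d+1)/\eta)^d$ points. The union $\cN=\bigcup_q\cN_q$ has the required size.

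Now fix $w$. The slack $s=s_w$ is an affine function with $0\le s\le2dWA$ on $P$. Consider the convex body $K=\{p\in P:s(p)\le1\}$, and let $c$ be its centroid. The Minkowski--Radon inequality states that $-(K-c)\subset d(K-c)$. Hence $K-K\subset(d+1)(K-c)$, and so
\begin{equation}\label{E:centroid}
c\pm\frac z{d+1}\in P\qquad\text{for all }z\in K-K .
\end{equation}

Write $c=\sum\beta_ix_i$ in a simplex of the triangulation. Let $\nu_i$ be the smallest allowed value that is at least $\beta_i$, and let $q\in\mathcal Q$ be the resulting point. Since $\beta_i\le\nu_i\le2\beta_i+2^{-J}$, the sum $S=\sum\nu_i$ lies in $[1,3]$, and
$$
s(q)\le2s(c)+(d+1)2^{-J}\cdot2dWA\le3 .
$$
For $z\in M_q$ we have $0\le s(q+z)=s(q)-\ip wz$. Therefore $|w|_q\le3$, and there is $u^*\in\cN_q$ with $|u^*-w|_q\le\eta/(3(d+1))$.

Since $\nu_i\ge\beta_i$, we can write $q=c/S+(1-1/S)p$ with $p\in P$. By \eqref{E:centroid} and convexity, $K-K\subset3(d+1)M_q$. Thus
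\begin{equation}\label{E:cap}
\ip{u^*-w}z\le\eta\qquad\text{for all }z\in K-K .
\end{equation}

Finally, let $Y$ contain a maximizer $x^*$, and suppose $\sigma=\|w\|_Y\ge1$. For each $y\in Y$, the point $x^*+(y-x^*)/\sigma$ lies in $K$. So $(Y-Y)/\sigma\subset K-K$, and \eqref{E:cap} finishes the proof.
\end{proof}

\section{The decision tree}\label{S:tree}

An \textbf{attempt} consists of a search followed by a check. We will show that the check never accepts a wrong answer, and that each attempt is accepted with probability at least $1/2$. The tree repeats independent attempts until one is accepted.

\subsection{Parameters}

Let $\delta$ be the power of two with $1/(120d^2)<\delta\le1/(60d^2)$, and put $\eta=\delta/(4d^4)$. Set
$$
Q=480d^5W+160L^2W,\qquad A=d!\,Q^d .
$$
Let $\cN$ be given by Proposition \ref{P:net} for these $A$ and $\eta$. Since $\log Q=O(\ell)$, we have $\log|\cN|=O(d\ell)$. Finally, put
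$$
T=L+\lceil\log_2|\cN|\rceil+1=O(d\ell),\qquad r=\lceil\log_2(6T)\rceil .
$$

Every test below will be a vector in $Z=\Z^d\cap[-Q,Q]^d$. This lets us reduce to bounded weights. Given $w$, consider the following system in the unknown $u$, with $z$ ranging over $Z$:
$$
\ip uz\ge1\ \text{ if }\ip wz>0,\qquad\ip uz=0\ \text{ if }\ip wz=0 .
$$
A large multiple of $w$ is a solution, and the constraints have rank $d$. So the solution set has a vertex $\bar w$, and $\|\bar w\|_\infty\le A$ by Cramer's rule. The vectors $w$ and $\bar w$ give the same answer to every test. They also have the same maximizers, since $X-X\subset Z$. We may therefore assume in the analysis that
\begin{equation}\label{E:normal}
\|w\|_\infty\le A,\qquad\text{and every nonzero slack on $X$ is at least }1 .
\end{equation}

\subsection{The search}

The search maintains a set $Y\subset X$ and a set of candidates $\cA\subset\cN$. It starts with $Y=X$ and $\cA=\cN$. One \textbf{round} goes as follows.
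\begin{enumerate}
\item Draw $r$ independent probes for $Y$. Among these and their negatives, find a vector $h$ maximizing $\rho=\ip wh$. If $\rho=0$, stop and propose $Y$.
\item Draw $r$ new independent probes $g_1,\dots,g_r$. For each $i$, run a binary search with the tests $\delta^{-1}g_i-ah$, for integers $|a|\le d^2/\delta$. This produces a number $a_i$ within $\delta$ of $\ip w{g_i}/\rho$, provided that this ratio lies in $[-d^2,d^2]$.
\item Say that $u\in\cA$ \textbf{survives} if $\ip uh>0$ and
$$
\left|\frac{\ip u{g_i}}{\ip uh}-a_i\right|\le2\delta\qquad\text{for all }i .
$$
\item If fewer than half of the candidates survive, replace $\cA$ by the survivors. Otherwise choose a uniformly random survivor $u$, put $v=u/\ip uh$, and replace $Y$ by
$$
Y'=\Big\{y\in Y:\max_{y'\in Y}\ip v{y'-y}\le\tfrac14\|v\|_Y\Big\}.
$$
\end{enumerate}
The attempt is abandoned if $\cA$ becomes empty, or if the search has not stopped within $T$ rounds. A round uses $O(r\log(2d))$ tests.

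Let $u^*\in\cN$ be the approximation to $w$ from Proposition \ref{P:net}.

\begin{lemma}\label{L:round}
Suppose that at the start of a round $u^*\in\cA$, the set $Y$ contains all maximizers, and $\sigma=\|w\|_Y>0$. Then with probability at least $1-3\cdot2^{-r}$, the search does not stop, $u^*$ survives, and any replacement of $Y$ by $Y'$ satisfies
\begin{equation}\label{E:shrink}
s_w\le\sigma/3\ \text{ on }Y',\qquad s_w>\sigma/6\ \text{ on }Y\setminus Y' .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{L:probe}, we have $\sigma/d\le\rho\le d\sigma$ outside an event of probability $2^{-r}$. Condition on an $h$ for which this holds. Put $w'=w/\rho$ and $\sigma'=\sigma/\rho\ge1/d$. Then $|\ip{w'}{g_i}|\le d^2$, so each $a_i$ is within $\delta$ of $\ip{w'}{g_i}$.

By \eqref{E:normal} we have $\sigma\ge1$, and so $\|u^*-w\|_Y\le\eta\sigma$. Hence the values of $u^*/\rho$ and $w'$ differ by at most $\varepsilon=d^2\eta$ on $h$ and on each $g_i$. Since $\ip{w'}h=1$, it follows that $\ip{u^*}h>0$ and
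$$
\left|\frac{\ip{u^*}{g_i}}{\ip{u^*}h}-\ip{w'}{g_i}\right|\le\frac{\varepsilon+d^2\varepsilon}{1-\varepsilon}\le4d^4\eta=\delta .
$$
So $u^*$ survives.

Call $u\in\cA$ \emph{bad} if $\ip uh>0$ and $v=u/\ip uh$ satisfies $\|v-w'\|_Y>3d\delta$. If a bad candidate survives, then for all $i$,
$$
|\ip{v-w'}{g_i}|\le3\delta<\|v-w'\|_Y/d .
$$
By Lemma \ref{L:probe}, this has probability at most $2^{-r}$. A survivor is chosen only when there are at least $|\cA|/2$ of them. Hence a bad candidate is chosen with probability at most $2\cdot2^{-r}$.

Suppose that the chosen candidate is not bad. Then $\|v-w'\|_Y\le3d\delta\le\sigma'/20$. Thus $\|v\|_Y$ is within $\sigma'/20$ of $\sigma'$, and $\max_{y'\in Y}\ip v{y'-y}$ is within $\sigma'/20$ of $s_{w'}(y)$ for each $y\in Y$. So the points that are kept have $s_{w'}\le\frac{25}{80}\sigma'$, and the points that are removed have $s_{w'}>\frac{15}{80}\sigma'$. This gives \eqref{E:shrink}.
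\end{proof}

\begin{prop}\label{P:search}
With probability at least $1/2$, the search proposes exactly the set of maximizers, and \eqref{E:shrink} holds at every replacement of $Y$.
\end{prop}

\begin{proof}
The conclusion of Lemma \ref{L:round} keeps $u^*$ in $\cA$ and keeps all maximizers in $Y$. With probability at least $1-3T2^{-r}\ge1/2$, it holds in each of the first $T$ rounds that starts with $\|w\|_Y>0$. We work on this event.

At most $\log_2|\cN|$ rounds replace $\cA$, since each halves it and $u^*$ remains. Next, consider the rounds that replace $Y$. Their values of $\sigma$ are positive, and each is at most a third of the previous one. So these values have distinct subset sums. Each has the form $\ip wz$ with $z\in X-X$, and the corresponding vectors $z$ are therefore dissociated. Hence there are at most $L$ such rounds.

It follows that some round among the first $T$ starts with $\|w\|_Y=0$. At that point $Y$ is the set of maximizers, and the search stops.
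\end{proof}

\subsection{The check}

Suppose the search proposes $Y$. List the points of $X$, starting with those of $Y$ and continuing with the others in the reverse order of their removal. Fix $\hat x\in Y$. Go through the list, and keep the vector $\hat x-x$ whenever this leaves the kept vectors dissociated. This gives vectors $z_1,\dots,z_p$ with $p\le L$.

Let $j(x)$ be the number of vectors kept once $x$ has been processed. Then
\begin{equation}\label{E:rep}
\hat x-x=\sum_{i\le j(x)}\alpha_i(x)z_i\qquad\text{for some }\alpha_i(x)\in\{-1,0,1\}.
\end{equation}
This is clear if $\hat x-x$ was kept. If it was not, then adding it creates two equal subset sums, exactly one of which involves it.

Put $y_i=\ip w{z_i}$. Test the signs of the $y_i$, and reject if one is negative. Sort them. For each two consecutive positive values in sorted order, estimate their ratio in $(0,1]$ by binary search, using a number in $[0,1]$ with error at most $1/(20L^2)$. All of this takes $O(L\log(2L))$ tests, each in $Z$.

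By multiplying estimates, we know $y_i/y_{i'}$ to within $1/(20L)$ whenever $y_i\le y_{i'}$ and $y_{i'}>0$. Let $\mu(x)=\max_{i\le j(x)}y_i$, where an empty maximum is $0$. If $\mu(x)>0$, then \eqref{E:rep} gives an estimate $e(x)$ with
$$
\left|e(x)-\frac{\ip w{\hat x-x}}{\mu(x)}\right|\le\frac1{20}.
$$
The check \textbf{accepts} if $\mu(x)=0$ for all $x\in Y$, while $\mu(x)>0$ and $e(x)>1/20$ for all $x\notin Y$.

\begin{proof}[Proof of Theorem \ref{T:opt}]
If the check accepts, then $\ip w{\hat x-x}$ is zero on $Y$ and positive off $Y$. So the output is correct.

Now suppose that the event in Proposition \ref{P:search} occurs. Then each $y_i$ is a slack, and $\mu=0$ on $Y$. Let $x\notin Y$ be removed in a round with value $\sigma$. All points listed up to $x$ were still present at the start of that round, so $\mu(x)\le\sigma$. Also $s_w(x)>\sigma/6$ by \eqref{E:shrink}, which forces $\mu(x)>0$ by \eqref{E:rep}. Hence $e(x)>1/6-1/20>1/20$, and the check accepts.

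The expected number of attempts is therefore at most $2$. Each uses
$$
O\big(Tr\log(2d)+L\log(2L)\big)=O\big(d\ell\log^2(d\ell)\big)
$$
tests.

For the lower bound, consider a run that outputs $\hat x$ on input $w$. Let $u$ be orthogonal to all its tests. The same run occurs on $w+tu$ for every real $t$, so $\hat x$ maximizes all of these objectives. Letting $t\to\pm\infty$ shows that $\ip u\cdot$ is constant on $X$. The tests thus span a space of dimension at least $d$.
\end{proof}

\section{Augmenting paths}\label{S:paths}

Throughout this section, $w$ is a generic $n\times m$ array.

\subsection{Path families as matchings}

We build a plane bipartite graph $\Gamma$. Replace each cell $c$ by a white vertex $c^-$ and a black vertex $c^+$, joined by a \textbf{cell edge}. Join $c^+$ to $(c+(1,0))^-$ and to $(c+(0,1))^-$ whenever those cells exist. For $x\in[n]$, attach a black terminal $a_x$ to $(x,1)^-$ and a white terminal $b_x$ to $(x,m)^+$. All degrees are at most $3$. We draw $\Gamma$ in a rectangle, with the $a_x$ on its bottom side and the $b_x$ on its top side.

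A \textbf{fractional matching} is a function $y\ge0$ on edges that sums to $1$ at each nonterminal vertex. Its \textbf{boundary values} are its values on the terminal edges, and its weight is
$$
w(y)=\sum_cw_c\big(1-y(c^-c^+)\big).
$$
We call $y$ \textbf{optimal} if it has the largest weight among fractional matchings with the same boundary values. Integral matchings correspond to families of disjoint up-right paths from the bottom row to the top row. The matching consists of the steps of the paths, the terminal edges at their ends, and the cell edges of unused cells.

For an oriented path or cycle $C$, let $\chi_C$ be $+1$ on edges traversed from black to white, and $-1$ on its other edges. Let $w[C]$ be the sum of $\pm w_c$ over the cell edges of $C$, with the plus sign when $C$ goes from $c^-$ to $c^+$. Adding $\epsilon\chi_C$ to $y$ changes $w(y)$ by $\epsilon w[C]$.

Every cycle contains a cell edge, because the remaining edges form disjoint zigzag paths between consecutive antidiagonals, together with the terminal edges. By genericity, $w[C]\ne0$ for every cycle $C$.

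Let $M_{i,j}$ be a matching attaining $G(i,j)$. The symmetric difference of two of these matchings contains no cycle, since exchanging along it would improve one of them. So $M_{i,j}$ is unique, and for $j\ge1$,
$$
M_{i,j}-M_{i,j-1}=\chi_{P_{i,j}},\qquad\lambda^{(i)}_j=w[P_{i,j}],
$$
where $P_{i,j}$ is a simple path from $a_j$ to $b_{i-j+1}$. These are the \textbf{augmenting paths}. There are at most $mn$ of them.

\begin{lemma}\label{L:mid}
The midpoint $y_{i,j}=(M_{i,j-1}+M_{i,j})/2$ is optimal.
\end{lemma}

\begin{proof}
Fix the boundary values of $y_{i,j}$, except that the values at $a_j$ and $b_{i-j+1}$ may range over $[0,1]$. The resulting polytope of fractional matchings is integral, because $\Gamma$ is bipartite. At its vertices the two free values are equal, so each vertex is a competitor for $G(i,j-1)$ or for $G(i,j)$. A point with free values $1/2$ is a convex combination giving total mass $1/2$ to each kind of vertex. Its weight is thus at most $(G(i,j-1)+G(i,j))/2$.
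\end{proof}

\subsection{The noncrossing property}

A walk arriving at a vertex of degree $3$ can continue in two ways. Give the \textbf{label} $1$ to the left turn at a black vertex and to the right turn at a white vertex. Give the label $0$ to the other turn.

\begin{lemma}\label{L:cross}
Let $P\ne P'$ be augmenting paths. Let $S$ be a component of $P\cap P'$ that contains an edge and has no terminal as an end. Walk out of $S$ along $P$ through each of its two ends. Then the two turns made have different labels.
\end{lemma}

\begin{proof}
Let $y=y_{i,j}$ and $y'=y_{i',j'}$ be the midpoints for $P$ and $P'$. Regard $z=y-y'$ as a flow, directed from black to white where it is positive and from white to black where it is negative. It is conserved at every nonterminal vertex.

We first claim that the sources and the sinks of $z$ lie on two disjoint arcs of the boundary. The value of $y$ at $a_x$ is $1$, $1/2$ or $0$ according as $x<j$, $x=j$ or $x>j$. So $z$ does not change sign along the bottom side. On the top side, assume without loss of generality that $i\ge i'$. For $x\le i'$, the values of $y$ and $y'$ at $b_x$ are translates of one increasing step function, with values $0,1/2,1$. So $z$ does not change sign there. For $x>i'$ we have $y'=0$ at $b_x$, so $z\ge0$. The boundary thus consists of three arcs, none of which contains both a source and a sink. This proves the claim.

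On $S$ we have $y=y'=1/2$. At each end of $S$, the paths $P$ and $P'$ leave by different edges, on which $z$ equals $1/2$ and $-1/2$ respectively. On all other edges meeting $S$, the flow $z$ vanishes. Contract $S$ to a point $o$. Then two edges of the flow enter $o$ and two leave it.

The contracted flow has no directed cycle. Such a cycle would lift to a cycle $C$ of $\Gamma$ whose edges either follow $z$ or belong to $S$. For small $\epsilon>0$, both $y-\epsilon\chi_C$ and $y'+\epsilon\chi_C$ would be fractional matchings, with the same boundary values as $y$ and $y'$ respectively. Since $w[C]\ne0$, one of them would contradict Lemma \ref{L:mid}.

Follow the two entering edges backward to sources, and the two leaving edges forward to sinks. By acyclicity, the backward paths meet the forward paths only at $o$. The backward paths and the arc of sources contain a simple closed curve through both entering edges. The forward paths and the arc of sinks contain one through both leaving edges. These curves meet only at $o$, so they cannot cross there. Hence entering and leaving edges do not alternate around $o$.

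Walking out of $S$, there is one left turn at each end, and these two edges are opposite each other in the cyclic order at $o$. By the previous paragraph, exactly one of them leaves $o$. At a black end the leaving edge belongs to $P$, and at a white end it belongs to $P'$. In both cases, the left turn is the leaving edge exactly when $P$ takes the label $1$. So $P$ takes this label at exactly one end.
\end{proof}

Let $D_s$ be the number of distinct oriented paths with $s+1$ edges that occur, in either orientation, inside an augmenting path.

\begin{prop}\label{P:count}
For all $a,b\ge1$ we have $D_{a+b}\le D_a+D_b$. In particular, $D_s\le12mns$.
\end{prop}

\begin{proof}
Fix an oriented edge $e$. Consider the oriented subpaths consisting of a \emph{past} of $a$ edges, then $e$, then a \emph{future} of $b$ edges. Order the futures lexicographically by their labels read away from $e$, with $0<1$. Order the pasts by their labels read away from $e$, with $1<0$.

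Take two such subpaths with different pasts and different futures. They lie in different augmenting paths, and Lemma \ref{L:cross} applies to the common component containing $e$. It says that their pasts are ordered in the same way as their futures. So the pairs (past, future) that occur form a chain in the product order. Their number is at most the number of pasts plus the number of futures. Summing over $e$ gives $D_{a+b}\le D_a+D_b$.

Finally, there are $2mn$ nonterminal vertices, and each is the middle of at most $6$ oriented paths with two edges. So $D_1\le12mn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:add}]
Order the edges of $\Gamma$ uniformly at random. Split each augmenting path by removing its highest edge, and continue recursively in the two remaining parts. Call every nonempty subpath that arises a \emph{piece}, including the whole path. The signed sum along a piece is obtained from those of its two parts and the removed edge with $O(1)$ additions and subtractions. Reversing a piece only changes the sign of this sum. It is therefore enough to bound the number of distinct pieces.

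A piece with $t$ edges that contains neither end of its path has two adjacent edges on that path, both higher than all of its own. For a given subpath with $t+2$ edges, this ordering has probability $2/((t+1)(t+2))$. Paths have fewer than $4mn$ edges. By Proposition \ref{P:count}, the expected number of distinct such pieces is at most
$$
\sum_{t\le4mn}\frac{2D_{t+1}}{(t+1)(t+2)}\le24mn\sum_{t\le4mn}\frac1{t+2}=O(mn\log(2mn)).
$$

A proper initial or final subpath with $t$ edges is a piece with probability at most $1/(t+1)$. These pieces and the whole paths add $O(\log(2mn))$ per path in expectation. Some ordering of the edges therefore gives $O(mn\log(2mn))$ pieces in total.
\end{proof}

\section{Consequences}\label{S:cons}

\begin{proof}[Proof of Corollary \ref{C:many}]
Apply Theorem \ref{T:opt} to $X=X_1+\dots+X_t$, with $W=t$. (If $X$ is a single point, no tests are needed.) Write any maximizer as $x_1+\dots+x_t$ with $x_p\in X_p$. Its value is the sum of the $t$ maxima, so each $x_p$ is a maximizer in $X_p$.
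\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rsk}]
We treat one pattern, since the other follows by transposition. For $j\ge1$, let $X_{i,j}\subset\{0,1\}^{mn}$ consist of the indicator vectors of the families competing for $G(i,j)$. Let $X$ be the Minkowski sum of these at most $mn$ sets. By Theorem \ref{T:opt}, we can find all maximizers of $w$ on $X$ with $O(mn\log^3(2mn))$ expected tests.

Among these maximizers, choose a vertex $\hat x$ of the convex hull of $X$. It is the unique maximizer for an open set of weights, and hence for some generic $w^\circ$. Thus $\hat x$ is the sum of the optimal families for $w^\circ$. As in the previous proof, each of these families is also optimal for $w$. So the circuit given by Theorem \ref{T:add} for $w^\circ$ computes every $\lambda^{(i)}_j$ correctly at $w$.

For the lower bound, let $u$ be orthogonal to all tests in some run on $w$. The same linear formulas are then correct at $w+tu$ for all real $t$. In particular, $G(n,1)$ is an affine function of $t$ along this line. Comparing its slopes as $t\to\pm\infty$ shows that all up-right paths from $(1,1)$ to $(n,m)$ have the same $u$-weight. Flipping a corner of a path gives $u_{(x+1,y)}=u_{(x,y+1)}$ for all $x<n$ and $y<m$. These are $(m-1)(n-1)$ independent conditions on $u$, so there were at least that many tests.
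\end{proof}

\section{Concluding remarks}\label{S:end}

\subsection*{Restricting the tests}

Randomness enters Theorem \ref{T:opt} through the probes, which let us check a candidate with far fewer than $d$ tests. The probes are sums of many differences of feasible points, so the theorem does not apply to the comparison model of \cite{CA}.

\begin{problem}
Does the bound of Theorem \ref{T:opt} hold, up to logarithmic factors, for deterministic trees? For $0/1$ sets, does it hold when every test compares two feasible points?
\end{problem}

\subsection*{Running time}

Theorem \ref{T:rsk} shows that a cubic lower bound for RSK cannot come from counting linear tests, or from the cost of evaluating a linear piece. What remains is the cost of choosing and forming the tests.

\begin{problem}
Can RSK on $k\times k$ arrays be computed in time $O(k^{3-\epsilon})$ for some $\epsilon>0$?
\end{problem}

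\end{document}
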